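\documentclass[10pt,leqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[textwidth=15cm,textheight=22cm,centering]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Rc}{\mathcal R}
\newcommand{\m}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}

\title[Strong competition with arbitrary interaction graph]{Limit profiles and sharp regularity of the free boundaries for strongly competing Schr\"odinger equations with arbitrary interaction graph}
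\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35R35, 35B25, 35B65, 35J47, 58E20}
\keywords{Segregation, interaction graph, reflection law, harmonic maps, CAT(0) cube complexes, \L ojasiewicz inequality}

\begin{document}

\begin{abstract}
We consider the limit $\beta\to+\infty$ in the system
\[
-\Delta u_i=f_{i,\beta}-\beta\sum_j a_{ij}u_i|u_i|^{p-1}|u_j|^{p+1},
\]
where $(a_{ij})$ is any nonnegative symmetric matrix with zero diagonal, so that the competing pairs form an arbitrary graph. Solutions may change sign and need not be minimal. We prove that the limit profiles are energy minimizing maps into a CAT(0) cube complex, up to a quadratic error due to the forcing terms. Each component is $C^1$ up to its free boundary, which is a $C^1$ hypersurface wherever the gradient does not vanish. The usual reflection law is replaced by a flow condition on the graph.

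This regularity is sharp: for five components in the plane, the regular part of a free boundary can fail to be $C^{1,\alpha}$ for every $\alpha>0$. As a by-product, harmonic maps into CAT(0) cube complexes have continuous, but in general not H\"older continuous, energy density.
\end{abstract}

\maketitle

\section{Introduction}

Mixtures of Bose--Einstein condensates and penalized optimal partition problems lead to elliptic systems of the form
\begin{equation}\label{sys}
-\Delta u_i=f_i(x)-\beta\,u_i|u_i|^{p-1}\sum_{j=1}^d a_{ij}|u_j|^{p+1}\quad\text{in }\Omega\subset\R^N,\qquad i=1,\dots,d.
\end{equation}
Here $N\ge2$, $p>0$, $\beta>0$, $a_{ij}=a_{ji}\ge0$ and $a_{ii}=0$. We deal with bounded solutions and bounded $f_i$, so the usual reaction terms $f_i(x,u)$ are included. Write $i\sim j$ when $a_{ij}>0$. This relation is the \emph{interaction graph}. As $\beta\to+\infty$, adjacent components segregate and the other ones are free to overlap. Three questions present themselves:
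\begin{itemize}
\item[($i$)] are bounded families of solutions compact?
\item[($ii$)] which problem do their limits solve?
\item[($iii$)] how regular are the limits and their free boundaries?
\end{itemize}
The existing answers concern very particular graphs. We treat all of them.

\subsection{Review of known results}
For the complete graph and positive solutions of the cubic system, the theory was developed in \cite{CTV,CL,NTTV,TT,SZ}. Some systems with vanishing coefficients were studied in \cite{CL,RTT}. Soave, Tavares, Terracini and Zilio \cite{STTZ} asked what happens when some $a_{ij}$ are zero. They treated the case where the indices are divided into groups and $i\sim j$ exactly when $i$ and $j$ lie in different groups.

\begin{thmA}[\cite{STTZ}]
In the grouped case, under suitable assumptions on the reaction terms, bounded families of solutions are bounded in $C^{0,\alpha}_{\rm loc}$ for all $\alpha<1$, and their limits are locally Lipschitz. Outside a set of dimension at most $N-2$, the interface between different groups is a hypersurface of class $C^{1,\alpha}$ for some $\alpha>0$, and $|\nabla u|$ has the same trace on its two sides.
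\end{thmA}

For the complete graph, question ($ii$) was settled by Dancer, Wang and Zhang, who proved a conjecture of Terracini. Together with a result of Wang and Zhang, their theorem gives the following.

\begin{thmB}[\cite{DWZ,WZ}]
For the complete graph, $p=1$ and $f_i=0$, limits of positive solutions satisfy $-\Delta(u_i-\sum_{j\ne i}u_j)\ge0$. They minimize the Dirichlet integral among segregated maps.
\end{thmB}

In both theorems the interfaces lie in the common zero set of all the components, and this is what makes Almgren's frequency function effective. For a general graph this fails. Each component has its own free boundary, and two of these may cross, touch, or coincide on a region and then separate. The segregation produced by interactions of three or more components, studied in \cite{ST,GiS}, is a different problem.

\subsection{The problem under investigation}
We make no assumption on the graph. Compactness is a preliminary step.

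\begin{theorem}\label{t:holder}
For $\alpha\in(0,1)$ there is $C$, independent of $\beta$, such that every solution of \eqref{sys} in $B_2$ satisfies
$\|u\|_{C^{0,\alpha}(B_1)}\le C\big(\|u\|_{L^\infty(B_2)}+\|f\|_{L^\infty(B_2)}\big)$.
\end{theorem}

\begin{definition}
For $\Lambda\ge0$, the class of \emph{limit profiles} $\Lc_\Lambda(\Omega)$ consists of the maps which, on each $\Omega'\Subset\Omega$, are uniform limits of solutions of \eqref{sys} with $\beta_n\to+\infty$ and $\limsup_n\max_i\|f_{i,n}\|_\infty\le\Lambda$.
\end{definition}

Limit profiles take values in the cone
\[
X=\{s\in\R^d:\ s_is_j=0\text{ whenever }i\sim j\}.
\]
With its length metric $d_X$, this is a CAT(0) cube complex (see the appendix). A locally bounded map in $H^1_{\rm loc}(\Omega;X)$ is \emph{harmonic} if, on each ball $B\Subset\Omega$, it minimizes $\int_B|\nabla u|^2$ among $X$-valued maps with the same trace. The unique minimizer with a given trace is the \emph{harmonic replacement}.

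\begin{theorem}\label{t:limit}
Let $u\in\Lc_\Lambda(\Omega)$ and let $v$ be its harmonic replacement in a ball $B_r\Subset\Omega$. Then
\[
d_X(u,v)\le C(N,d)\Lambda r^2\quad\text{in }B_r.
\]
The class $\Lc_0(\Omega)$ is exactly the class of harmonic maps into $X$.
\end{theorem}

Thus, without forcing, a limit profile is determined in any ball by its boundary values. It depends neither on $p$ nor on the size of the nonzero $a_{ij}$.

It is convenient to separate positive and negative parts. A \emph{phase} is a pair $P=(i,\pm)$, and $u_P=u_i^\pm\ge0$. Two phases \emph{compete}, written $P\sim Q$, if their indices are adjacent or if they are the two signs of one index. We put $\Omega_P=\{u_P>0\}$ and $\Gamma_P=\Omega\cap\pa\Omega_P$. The following is our main result.

\begin{theorem}\label{t:reg}
Every $u\in\Lc_\Lambda(\Omega)$ is locally Lipschitz, and the following hold for every phase $P$.
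\begin{enumerate}
\item The gradient of $u_P$ extends continuously from $\Omega_P$ to $\Omega_P\cup\Gamma_P$. At each $x\in\Gamma_P$ we have $u_P(x+h)=(\nabla u_P(x)\cdot h)^++o(|h|)$.
\item Near each point of $\Rc_P=\{x\in\Gamma_P:\nabla u_P(x)\ne0\}$, the set $\Omega_P$ is a $C^1$ domain.
\item \emph{(Reflection law.)} For each $x\in\Omega$ there are numbers $m_{PQ}=m_{QP}\ge0$, which vanish unless $P\sim Q$ and $x\in\Rc_P\cap\Rc_Q$, such that
\[
|\nabla u_P(x)|^2=\sum_Qm_{PQ}\qquad\text{whenever }x\in\Gamma_P.
\]
\item If $\Lambda=0$, then $\Rc_P$ is dense in $\Gamma_P$ and $\Delta u_P=|\nabla u_P|\,\mathcal H^{N-1}\llcorner\Rc_P$. Moreover, the matrix $(\pa_ku\cdot\pa_lu)$ has a continuous representative, with local modulus $C|\log r|^{-\tau}$ for some $\tau=\tau(d)>0$.
\end{enumerate}
\end{theorem}

One may think of $m_{PQ}$ as the pressure that $P$ and $Q$ exert on each other. In view of Theorem A one would expect $C^{1,\alpha}$ in item (2). This is false.

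\begin{theorem}\label{t:ex}
Let $N=2$ and let the graph be the path $1\sim2\sim3\sim4\sim5$. There are a nonnegative $u\in\Lc_0(B_1)$ and a point $z\in\pa\{u_1>0\}$ with $\nabla u_1(z)\ne0$, such that for no $\alpha>0$ is the curve $\pa\{u_1>0\}$ of class $C^{1,\alpha}$ near $z$. The function $|\nabla u|^2$ is not H\"older continuous at $z$.
\end{theorem}

The fine regularity theory of harmonic maps into complexes \cite{GS,DM} requires adjacent cells to lie in a common flat, or in a common smooth submanifold. General cube complexes do not have this property. For them we obtain:

\begin{corollary}\label{c:cube}
A harmonic map from an open subset of $\R^N$ into a locally finite CAT(0) cube complex has continuous pull-back metric. Its energy density need not be H\"older continuous.
\end{corollary}

\begin{remark}
Suppose that all the competitors of $u_i$ vanish in an open set. There the $i$-th component of each harmonic replacement is a harmonic function, so Theorem \ref{t:limit} gives $\Delta u_i\in L^\infty$. In the grouped case, this shows that the zeros surrounded by a single group carry no singular measure. These are the points set aside in \cite{STTZ} for sign-changing solutions.
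\end{remark}

We do not estimate the Hausdorff dimension of $\Gamma_P\setminus\Rc_P$. For a general graph, a phase could be squeezed into a cusp between two tangent free boundaries, and we leave the size of this set open.

\subsection{Structure of the paper}
Section \ref{s:holder} contains a Hamiltonian inequality for radial envelopes, which is the source of the reflection law, and the proof of Theorem \ref{t:holder}. In Section \ref{s:limit} we show that convex functions of a limit profile are almost subharmonic, and deduce Theorem \ref{t:limit}. Section \ref{s:reg} proves Theorem \ref{t:reg}. Its core is a \L ojasiewicz inequality for the Weiss energy, in the spirit of \cite{Si,CSV}, which we derive from the convexity of the problem. Section \ref{s:ex} proves Theorem \ref{t:ex}. The facts about $X$ that we need are in the appendix.

\section{Proof of the uniform H\"older bounds}\label{s:holder}

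By Kato's inequality, solutions of \eqref{sys} satisfy
\begin{equation}\label{kato}
\Delta u_i^\pm\ge-|f_i|,\qquad \Delta|u_i|\ge\beta|u_i|^p\sum_ja_{ij}|u_j|^{p+1}-|f_i|.
\end{equation}
Hence $\Delta u_P\ge-\Lambda$ for $u\in\Lc_\Lambda$, and in particular $u\in H^1_{\rm loc}$.

\begin{lemma}\label{l:split}
Let $u\in\Lc_\Lambda(\Omega)$ and $u_k(x_0)\ne0$. Near $x_0$ we have $|\Delta u_k|\le\Lambda$ and $u_j=0$ for $j\sim k$. The remaining components form an element of $\Lc_\Lambda$ for the induced subgraph.
\end{lemma}

\begin{proof}
Let $j\sim k$. In a ball $B_{2\rho}(x_0)$, the function $w=|u_{j,n}|$ satisfies $w\le M$ and $\Delta w\ge c\beta_nw^p-C$. For $y\in B_\rho(x_0)$, the function $\eps+M|x-y|^2/\rho^2$ is a supersolution if $c\beta_n\eps^p=C+2NM/\rho^2$. So $w(y)\le\eps$, and $\beta_nw^{p+1}\to0$ uniformly in $B_\rho(x_0)$. The terms containing such a $u_j$ can therefore be absorbed in the forcing terms of the other equations.
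\end{proof}

\subsection{A Hamiltonian inequality}

\begin{lemma}\label{l:ham}
Let $u\in\Lc_0(\Omega)$, $B_\rho\Subset\Omega$ and $\delta(x)=\dist(x,\pa B_\rho)$. Let $I$ be a set of phases which are positive in $B_\rho$ and vanish somewhere on $\pa B_\rho$. Let $I^*$ be the set of phases competing with some member of $I$. Suppose that near $\pa B_\rho$, with $b_P,c_Q\ge0$,
\[
u_P\ge b_P\delta-C\delta^2\ \text{ in }B_\rho\quad(P\in I),\qquad u_Q\le c_Q\delta+C\delta^2\ \text{ outside }B_\rho\quad(Q\in I^*).
\]
Then $\sum_Ib_P^2\le\sum_{I^*}c_Q^2$.
\end{lemma}

\begin{proof}
After changing signs, the members of $I$ have the form $(i,+)$, and we identify them with their indices. Let $J$ be the set of indices adjacent to $I$. Centre the ball at $0$. For an approximating solution, whose index $n$ we omit, put $\eps=\max_i\|f_i\|_\infty$ and
\[
A_i(r)=\min_{\overline B_r}u_i\quad(i\in I),\qquad G_j(r)=\max_{\overline B_r}|u_j|\quad(j\in J).
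\]
We regard these as radial functions. They are envelopes of $u_i(tOx)$ and $|u_j(tOx)|$ over $t\in[0,1]$ and rotations $O$. Hence $\Delta A_i\le C_n$ and $\Delta G_j\ge-\eps$. Thus $A_i$ is nonincreasing and locally semiconcave in $r>0$, and $G_j$ is nondecreasing and locally semiconvex. At a point of twice differentiability,
\begin{align}
A_i'\,\Delta A_i&\ge A_i'\Big(\beta(A_i^+)^p\sum_{j\in J}a_{ij}G_j^{p+1}+\eps\Big),\label{eqA}\\
\Delta G_j&\ge\beta G_j^p\sum_{i\in I}a_{ij}(A_i^+)^{p+1}-\eps.\label{eqG}
\end{align}
Indeed, if the extremum is attained on $\pa B_r$, the envelope touches the solution there, and we use \eqref{sys} or \eqref{kato} in the viscosity sense. If it is attained inside, the first two derivatives of the envelope vanish at $r$. Then \eqref{eqA} is trivial, and \eqref{eqG} follows from \eqref{kato} at the interior maximum.

Set
\[
K=\sum_I(A_i')^2+\sum_J(G_j')^2,\qquad V=\frac{2\beta}{p+1}\sum_{I\times J}a_{ij}(A_i^+)^{p+1}G_j^{p+1}.
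\]
The singular part of $K'$ is nonnegative, because of the signs of the first and second derivatives of the envelopes. So, for $r$ near $\rho$, as measures,
\begin{equation}\label{eqH}
\big(r^{2N-2}(K-V)\big)'\ge-CV-C\eps\Big(\sum G_j'-\sum A_i'\Big).
\end{equation}
The nonnegative measures $\Delta G_j+\eps$ have locally bounded mass. Therefore \eqref{eqG} gives
\begin{equation}\label{eqV}
\int_{\rho/2}^rV\le C\sum_JG_j(r).
\end{equation}

Let $n\to\infty$, and denote limits by a bar. We have $\bar A_i(\rho)=\bar G_j(\rho)=0$. Along a subsequence, $K\to\bar K$ at almost every $r>\rho$. For $G_j'$, and for $A_i'$ where $\bar A_i<0$, this follows from uniform semiconvexity, since there $-A_i=\max_{\overline B_r}u_i^-$. Where $\bar A_i=0$ we have $\int|A_i'|\to0$ by monotonicity.

Integrate \eqref{eqH} from $r_1$ to such an $r$, and average over $r_1\in(\rho-h,\rho)$. By \eqref{eqV} and Jensen's inequality, in the limit
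\[
(\rho-h)^{2N-2}\sum_I\frac{\bar A_i(\rho-h)^2}{h^2}\le r^{2N-2}\bar K(r)+C\sum_J\bar G_j(r).
\]
Now let $h\to0$ and $r\downarrow\rho$. Each $u_i$, $i\in I$, is harmonic in $B_\rho$, so the lower limit of the left side is at least $\rho^{2N-2}\sum b_P^2$. The functions $-\bar A_i$ and $\bar G_j$ are semiconvex for $r\ge\rho$, so their derivatives tend to their right derivatives at $\rho$. Hence the limit of the right side is at most $\rho^{2N-2}\sum c_Q^2$.
\end{proof}

\begin{corollary}\label{c:self}
If $u\in\Lc_0(\Omega)$ and $u_j\equiv0$ for all $j\sim i$, then $u_i$ is harmonic in $\Omega$.
\end{corollary}

\begin{proof}
By symmetry it suffices to show that $u_i$ is superharmonic. If it is not, a quadratic polynomial $\phi$ with $\Delta\phi>0$ and invertible Hessian touches it strictly from below at some $x_0$.

As in \cite{JLM}, we can arrange that the test function has nonzero gradient. Indeed, suppose that $u_i-\phi(\cdot-y)$ attains its local minimum at the critical point of $\phi(\cdot-y)$ for all small $y$. Then $u_i(x)-u_i(x')\ge-C|x-x'|^2$ near $x_0$, so $u_i$ is locally constant, against $\Delta\phi>0$. After a translation and a quartic correction, we thus have a smooth $\phi$ touching strictly from below, with $\Delta\phi>0$ and $\nabla\phi\ne0$ in a small closed ball.

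Take $\eps>0$ small, and let $t\ge0$ be least such that $\phi-t+\eps(\phi-t)^+\le u_i$ in this ball. Contact occurs at an interior point $x_1$. We have $u_i(x_1)=0$, because $u_i$ is harmonic where it does not vanish. Let $g=|\nabla\phi(x_1)|$. For small $\rho$ and $z=x_1+\rho\nabla\phi(x_1)/g$, Taylor's formula gives $\phi-t\ge\frac g{2\rho}(\rho^2-|x-z|^2)$. Lemma \ref{l:ham} in $B_\rho(z)$ yields $(1+\eps)g\le g$, a contradiction.
\end{proof}

\begin{remark}\label{r:partial}
This proof uses only the convergence of $u_{i,n}$ and of $u_{j,n}$ for $j\sim i$. The other components may diverge.
\end{remark}

\subsection{Blow-up analysis}
We follow the scheme of \cite{NTTV,STTZ}, and use the Liouville theorem \cite[Lemma A.3]{STTZ}: \emph{if $U,V\ge0$ belong to $H^1_{\rm loc}(\R^N)$, have finite $\alpha$-H\"older seminorm on $\R^N$ with $\alpha<1$, and satisfy $\Delta U\ge\kappa U^pV^{p+1}$ and $\Delta V\ge\kappa V^pU^{p+1}$ with $\kappa>0$, then one of them vanishes identically.}

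\begin{proof}[Proof of Theorem \ref{t:holder}]
Multiplying $u$ and $f$ by a constant only changes $\beta$, so we assume $|u|,|f|\le1$. Let $\delta(x,y)$ be the distance from $\{x,y\}$ to $\pa B_{3/2}$. Suppose that along a sequence
\[
L_n=\max_i\sup_{x,y\in B_{3/2}}\delta(x,y)^\alpha\frac{|u_{i,n}(x)-u_{i,n}(y)|}{|x-y|^\alpha}\to\infty.
\]
Choose $x_n,y_n$ and an index, say $i=1$, realizing at least $L_n/2$. Put $r_n=|x_n-y_n|$ and
\[
v_n(x)=\frac{u_n(x_n+r_nx)}{|u_{1,n}(x_n)-u_{1,n}(y_n)|}.
\]
Since $\delta(x_n,y_n)/r_n\to\infty$, the components of $v_n$ have $\alpha$-H\"older seminorm at most $4$ on balls exhausting $\R^N$. They solve \eqref{sys} with some parameter $M_n$, and the forcing terms tend to zero. Let $U_n=v_{1,n}$ and $w_n=\sum_{j\sim1}|v_{j,n}|$. Along a subsequence $U_n-U_n(0)$ converges to a nonconstant function of sublinear growth. We reach a contradiction by showing that this function is harmonic.

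We have $|\Delta U_n|\le CM_n|U_n|^pw_n^{p+1}+o(1)$. Testing \eqref{kato} with a cut-off gives, for all $R>0$,
\begin{equation}\label{mass}
\limsup_nM_n\fint_{B_R}\big(|U_n|^pw_n^{p+1}+|U_n|^{p+1}w_n^p\big)\le CR^{\alpha-2}.
\end{equation}

\emph{Case 1: $w_n(0)\to\infty$.} Then $w_n/w_n(0)\to1$ locally uniformly. Put $V_n=M_nw_n(0)^{p+1}$. If $|U_n(0)|\to\infty$, letting $R\to\infty$ in \eqref{mass} gives $V_n|U_n(0)|^p\to0$. Otherwise $|U_n|$ converges to a nonzero subharmonic function $U=O(|x|^\alpha)$. It satisfies $\fint_{B_R}U^p\ge cR^{-\alpha}$ for large $R$, so \eqref{mass} gives $V_n\to0$. In both situations $\Delta U_n\to0$.

\emph{Case 2: $w_n(0)$ is bounded and $|U_n(0)|\to\infty$.} Then $w_n/|U_n|\to0$, and the second term in \eqref{mass} shows that $\Delta U_n\to0$ in $L^1_{\rm loc}$.

\emph{Case 3: both are bounded.} If $M_n\to0$ we are done. Otherwise we may assume $M_n\ge c>0$. By \eqref{kato} and the Liouville theorem, $v_{j,n}\to0$ for each $j\sim1$. The limit of $U_n$ is then harmonic. This is clear if $M_n$ is bounded, and follows from Corollary \ref{c:self} and Remark \ref{r:partial} if $M_n\to\infty$.
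\end{proof}

\section{Properties of the limit profiles}\label{s:limit}

If $u\in\Lc_\Lambda$, then $u(x_0+r\,\cdot)/k\in\Lc_{\Lambda r^2/k}$. By Theorem \ref{t:holder} and a diagonal argument, a locally bounded sequence $u_n\in\Lc_{\Lambda_n}$ with $\Lambda_n\to0$ has a subsequence converging locally uniformly to an element of $\Lc_0$.

We first identify the piecewise linear profiles. The condition that appears is the flow criterion for geodesics in orthant spaces, due to Owen and Provan \cite{OP}.

\begin{lemma}\label{l:flat}
Let $w:\R^N\to X$ satisfy $w_P=(\xi_P\cdot x)^+$ for all $P$. If $w\in\Lc_0$, there are $m_{PQ}=m_{QP}\ge0$, vanishing unless $P\sim Q$, with $|\xi_P|^2=\sum_Qm_{PQ}$. Whenever such numbers exist, $w$ is harmonic and maps lines to geodesics of constant speed.
\end{lemma}

\begin{proof}
Nonzero vectors $\xi_P,\xi_Q$ with $P\sim Q$ point in opposite directions. Fix a unit vector $\nu$, and let $I_\pm$ be the set of phases with $\xi_P\in\pm(0,\infty)\nu$. For $I\subset I_+$, Lemma \ref{l:ham} in $B_1(\nu)$ gives
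\[
\sum_{P\in I}|\xi_P|^2\le\sum_{Q\in I^*\cap I_-}|\xi_Q|^2.
\]
The same holds with $I_+$ and $I_-$ exchanged. These are Hall's conditions, and the max-flow min-cut theorem provides the numbers $m_{PQ}$ on $I_+\times I_-$.

Given the $m_{PQ}$, every $X$-valued $H^1$ map $s$, of any number of variables, satisfies
\[
|\nabla s|^2\ge\sum_{\{P,Q\}:\,m_{PQ}>0}m_{PQ}\Big|\nabla\Big(\frac{s_P}{|\xi_P|}-\frac{s_Q}{|\xi_Q|}\Big)\Big|^2.
\]
For $w$, and for its restriction to a line, equality holds and the functions in brackets are affine. So these maps minimize the energy.
\end{proof}

The blow-up in the next proof is modelled on an argument for two-phase harmonic measure; see \cite{KPT}.

\begin{proposition}\label{p:convex}
If $u\in\Lc_\Lambda(\Omega)$ and $\Phi:X\to\R$ is $1$-Lipschitz and convex along geodesics, then $\Delta\Phi(u)\ge-d\Lambda$.
\end{proposition}

\begin{proof}
We use induction on $d$, the case $d=0$ being trivial.

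\emph{Step 1: the set $\{u\ne0\}$.} Suppose, say, that $y_0=u_k(x_0)>0$. By Lemma \ref{l:split}, near $x_0$ we can write $u=(u_k,u')$. This map takes values in the convex subset $[0,\infty)\times X'$ of $X$, and $u'$ is a limit profile with fewer components. Let $q\in[-1,1]$ be a subgradient of $\Phi(\cdot,u'(x_0))$ at $y_0$. The function $\Phi'(s)=\inf_{y\ge0}[\Phi(y,s)-qy]$ is convex and $1$-Lipschitz on $X'$. We have $\Phi(u)\ge qu_k+\Phi'(u')$, with equality at $x_0$. By induction the right side has Laplacian at least $-d\Lambda$. The mean value criterion now gives the claim in $\{u\ne0\}$.

\emph{Step 2: a rough bound.} Let $\m=\sum_P|\Delta u_P|$ and $\nu=\Delta\Phi(u)$. We show that $\nu\ge-5\m$. Given $s\in X$, let $O$ be the smallest closed orthant containing $s$, and let $q$ be a subgradient of $\Phi|_O$ at $s$, with $|q|\le1$. For $t\in X$, let $t'$ be its Euclidean projection on $O$. Then
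\[
\Phi(t)\ge\Phi(s)+q\cdot(t-s)-2|t-t'|_1,\qquad|t|_1\ge\sgn(s)\cdot t+|t-t'|_1.
\]
So $\Psi=\Phi+2|\cdot|_1$ has the supporting slope $q+2\sgn(s)$ at $s$. Therefore $\Psi$ extends to a convex function on $\R^d$ with $|\pa_i\Psi|\le3$. By mollification $\Delta\Psi(u)\ge-3\sum|\Delta u_i|$, and the bound follows. In particular $\nu$ is a measure.

\emph{Step 3: the set $\Gamma=\{u=0\}$.} First, $\m\llcorner\Gamma$ is singular with respect to Lebesgue measure. Indeed, almost every $x\in\Gamma$ is a density point of $\Gamma$ and a Lebesgue point of the measure $\Delta u_P$. There the functions $u_P(x+r\,\cdot)/r^2$ have bounded spherical means, hence are locally bounded, and they tend to zero in measure. So the density of $\Delta u_P$ at $x$ is zero.

Suppose that $\nu^-(\Gamma)>0$. By Step 2 and differentiation of measures, there is a point of $\Gamma$, say $0$, at which $r^{-N}\m(B_r)\to\infty$ and
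\[
|\nu-\lambda\m|(B_r)+\sum_P|\Delta u_P-\lambda_P\m|(B_r)=o(\m(B_r)),\qquad\lambda<0,\quad\lambda_P\ge0,\quad\sum\lambda_P=1.
\]
The function $h(r)=\fint_{\pa B_r}\sum u_P$ satisfies $h'(r)=(c_N+o(1))r^{1-N}\m(B_r)$. Hence $h(r)/r^2\to\infty$, and there are $r_n\to0$ with $h(4r_n)\le17h(r_n)$. The maps $u(r_n\cdot)/h(r_n)$ and the correspondingly rescaled measures are bounded in $B_3$. In the limit we obtain $v\in\Lc_0(B_2)$, with $v(0)=0$ and $v\not\equiv0$, and a measure $\bar\m\ne0$ such that
\[
\Delta v_P=\lambda_P\bar\m,\qquad\Delta\Phi_0(v)=\lambda\bar\m.
\]
Here $\Phi_0(s)=\lim_{t\downarrow0}(\Phi(ts)-\Phi(0))/t$ is convex and one-homogeneous.

If $\lambda_P=0$, then $v_P\equiv0$ by the maximum principle. If $\lambda_P>0$, Corollary \ref{c:self} shows that $\lambda_Q>0$ for some $Q\sim P$. Then $H_P=v_P/\lambda_P-v_Q/\lambda_Q$ is harmonic, $v_P=\lambda_PH_P^+$ and $\Delta H_P^+=\bar\m$. Blow up once more, at a zero of one $H_P$ where its gradient does not vanish. All the $H_P$ vanish there. Their linear parts agree up to sign, because the measures $\Delta H_P^+$ coincide. After a rotation and a normalization, we obtain an element $x_N^+a+x_N^-b$ of $\Lc_0$, of the form considered in Lemma \ref{l:flat}, with
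\[
\Phi_0(a)+\Phi_0(b)=\lambda<0.
\]
By that lemma $0$ is the midpoint of $a$ and $b$. This contradicts the convexity of $\Phi_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:limit}]
Let $B$ be a ball and let $v$ be the minimizer with a given bounded $X$-valued trace. For any $\beta_n\to\infty$, let $v_n$ minimize
\[
\int_B|\nabla w|^2+\frac{\beta_n}{p+1}\sum_{i,j}a_{ij}|w_i|^{p+1}|w_j|^{p+1}
\]
with the same trace. These maps are uniformly bounded, by truncation, and solve \eqref{sys} with $f=0$. Their energy is at most $\int_B|\nabla v|^2$. So every weak limit is an $X$-valued minimizer, and equals $v$. By Theorem \ref{t:holder} the convergence is locally uniform, and $v\in\Lc_0(B)$.

Now let $v$ have the trace of $u\in\Lc_\Lambda$, and use the sequence $\beta_n$ that defines $u$. Then $(u,v)$ is a limit profile for two disjoint copies of the graph, whose cone is $X\times X$. The function $d_X$ is convex and Lipschitz on this cone. Proposition \ref{p:convex} gives $\Delta d_X(u,v)\ge-C\Lambda$. Since $d_X(u,v)\in H^1_0(B)$, the estimate follows from the maximum principle. In particular, elements of $\Lc_0$ are harmonic.

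The same argument shows that
\begin{equation}\label{subh}
d_X(v,w)\text{ is subharmonic whenever }v,w\text{ are harmonic.}
\end{equation}
So a harmonic map coincides with the minimizer having its trace on any smooth $\Omega'\Subset\Omega$. The first paragraph, applied to $\Omega'$, shows that it belongs to $\Lc_0(\Omega)$.
\end{proof}

\section{Regularity of the free boundary}\label{s:reg}

From now on we use the phases as coordinates. This identifies $X$ with $\{s\in[0,\infty)^{2d}:s_Ps_Q=0\text{ for }P\sim Q\}$ and preserves lengths and energies. Until Lemma \ref{l:ray}, constants depend only on $N$ and $d$.

\subsection{Monotonicity formulae}
Let $v$ be harmonic. As in \cite{KS}, applying \eqref{subh} to translates of $v$ shows that $v$ is locally Lipschitz and that $|\pa_\xi v|^2$ is subharmonic for every $\xi\in\R^N$. Put
\[
\pi_{kl}=\pa_kv\cdot\pa_lv,\qquad\mu=\tfrac12\Delta\pi,\qquad Z=x\cdot\nabla v-v.
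\]
Then $\mu$ is a measure with values in the nonnegative matrices. In a ball where $v_P>0$, the function $v_P$ is harmonic and the other phases form a harmonic map. Hence
\begin{equation}\label{hess}
\mu\ge(\nabla^2v_P)^2\,dx\quad\text{in }\{v_P>0\}.
\end{equation}
Variations of the domain and variations of the form $(1+t\varphi)v$ give $\dv\pi=\frac12\nabla\tr\pi$ and $\Delta|v|^2=2\tr\pi$. Since $|Z|^2=\pi(x,x)-x\cdot\nabla|v|^2+|v|^2$, it follows that
\begin{equation}\label{divmu}
\dv\mu=\tfrac12\nabla\tr\mu,\qquad\tfrac12\Delta|Z|^2=\mu(x,x)\ge0.
\end{equation}
Define
\[
\theta(r)=r^{2-N}\tr\mu(B_r),\qquad W(r)=r^{-N}\int_{B_r}|\nabla v|^2-r^{-N-1}\int_{\pa B_r}|v|^2.
\]
The second quantity is a Weiss energy \cite{We}. Testing the two divergence identities with radial fields gives
\begin{equation}\label{mono}
\theta(R)-\theta(r)=2\int_{B_R\setminus B_r}\frac{\mu(x,x)}{|x|^N},\qquad W(R)-W(r)=2\int_{B_R\setminus B_r}\frac{|Z|^2}{|x|^{N+2}}.
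\end{equation}
To compare them, let $e(t)=t^{-N}\int_{B_t}|\nabla v|^2$. Green's formula gives $te'(t)=t^{-N}\int_{B_t}(t^2-|x|^2)\tr\mu$. The equation for $|v|^2$ gives $W(r)+|\pa B_1||v(0)|^2r^{-2}=r^{-2}\int_0^rt^2e'(t)\,dt$. Therefore
\begin{equation}\label{compare}
c\,\theta(r/2)\le W(r)+|\pa B_1|\,|v(0)|^2r^{-2}\le\theta(r).
\end{equation}

The next estimate says that $\mu$ is very small for a map which is both almost homogeneous and almost one-dimensional. Write $\nabla'=(\pa_1,\dots,\pa_{N-1})$.

\begin{lemma}\label{l:bilinear}
If $v$ is harmonic in $B_1$, then
\[
\theta(1/8)\le C\|Z\|_{L^2(B_1)}\big(\|Z\|_{L^2(B_1)}+\|\nabla'v\|_{L^2(B_{1/2})}\big).
\]
\end{lemma}

\begin{proof}
By \eqref{divmu}, $\int_{B_{1/2}}\mu(x,x)\le C\|Z\|^2$. Next, $w(x)=2v(x/2)$ is harmonic, and
\[
d_X(v(x),w(x))\le\int_{1/2}^1|Z(tx)|t^{-2}\,dt.
\]
Let $\mu'=\sum_{k<N}\mu_{kk}=\frac12\Delta|\nabla'v|^2$. Green's formula and Lemma \ref{l:cacc} give
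\[
\mu'(B_{1/4})\le C\Big(\fint_{B_{1/2}}|\nabla'v|^2-\fint_{B_{1/4}}|\nabla'v|^2\Big)=C\fint_{B_{1/2}}\big(|\nabla'v|^2-|\nabla'w|^2\big)\le C\|Z\|\,\|\nabla'v\|.
\]
Test the first identity in \eqref{divmu} with the field $(-\nabla'\varphi,\pa_N\varphi)$. The mixed terms cancel, and
\[
\frac12\int\Delta\varphi\,\tr\mu=\int\varphi_{NN}\,\mu'+\sum_{k,l<N}\int\varphi_{kl}\,\mu_{kl}.
\]
Take $\varphi=x_N^2\eta^2$, with $\eta\in C_c^\infty(B_{1/4})$ equal to $1$ on $B_{1/8}$. Then $\Delta\varphi\ge\eta^2-Cx_N^2$. Moreover $x_N^2\tr\mu\le2\mu(x,x)+C\mu'$, because $\mu\ge0$. Hence
\[
\tr\mu(B_{1/8})\le C\int_{B_{1/4}}\mu(x,x)+C\mu'(B_{1/4}).\qedhere
\]
\end{proof}

\subsection{A \L ojasiewicz inequality}
Set $\gamma=4^{-2d-2}$.

\begin{proposition}\label{p:loj}
If $u$ is harmonic in $B_2$ and $|\nabla u|\le1$, then
\[
W(1)\le C\big(W(2)-W(1)\big)^{(1+\gamma)/2}.
\]
\end{proposition}

\begin{proof}
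Let $\sigma>0$ satisfy $\sigma^2\ge W(2)-W(1)$. We show that $W(1)\le C\sigma^{1+\gamma}$. Since $W(1)\le|B_1|$, we may assume $\sigma$ small. By \eqref{divmu} and \eqref{mono}, $|Z|\le C\sigma$ in $B_{3/2}$. In particular $|u(0)|\le C\sigma$, so $|u|\le C$.

Write $E(\cdot)=\int_{B_1}|\nabla\cdot|^2$ and $\bar u_P=\fint_{\pa B_1}u_P$. Subharmonicity gives $u_P\le C\bar u_P$ in $B_{1/2}$. The bound on $Z$ carries this estimate outwards along rays, up to an error $C\sigma$. With Caccioppoli's inequality we get
\begin{equation}\label{size}
\sup_{B_{3/2}}u_P+E(u_P)^{1/2}\le C(\bar u_P+\sigma).
\end{equation}
There are $2d$ phases. So for some $\delta\in\{\gamma,4\gamma,\dots,4^{2d}\gamma\}$, no $\bar u_P$ lies in $(\sigma^{1-\delta},\sigma^{1-4\delta})$. Put $\kappa=\sigma^{1-\delta}$ and $\eps=\sigma^{4\delta}$. Call $P$ \emph{small} if $\bar u_P\le\kappa$, and \emph{large} otherwise. For a large phase $\sigma\le\eps\bar u_P$. Accordingly write $u=(u_L,u_s)$. A \emph{cluster} is a connected component of the competition graph restricted to the large phases.

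\emph{Step 1: clusters are almost one-dimensional.} In polar coordinates $(r,\vartheta)$, write $\tilde w=w/r$. Let $\zeta(r)\ge0$ be a cut-off supported in $(1/4,1)$ and equal to $1$ on the annulus $A=B_{3/4}\setminus B_{1/2}$. For a large phase $w=u_P$ we have $\int\nabla w\cdot\nabla(\zeta w)=0$. On the support of $\zeta$ we have $|\pa_r\tilde w|\le C\sigma$ and $\tilde w\le C\bar u_P$. Hence
\[
\int\zeta\big(|\nabla_\vartheta\tilde w|^2-(N-1)\tilde w^2\big)\le C\sigma\bar u_P.
\]
Let $P\sim Q$ be large, and set $g=u_P/\bar u_P-u_Q/\bar u_Q$. The two phases are segregated, so the same integral for $\tilde g$ is at most $C\eps$. Also $|\pa_r\tilde g|\le C\eps$, and $\tilde g$ has mean zero on $\pa B_1$. Expanding in spherical harmonics, we find a linear function $\ell_{PQ}=-\ell_{QP}$ with
\[
\|g-\ell_{PQ}\|_{H^1(A)}\le C\sqrt\eps.
\]
Thus $u_P/\bar u_P$ is within $C\sqrt\eps$ of $\ell_{PQ}^+$ in $L^2(A)$. This determines $\ell_{PQ}$ up to $C\sqrt\eps$, independently of $Q$. Consequently, for each cluster $S$ with at least two members there are orthonormal coordinates in which
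\begin{equation}\label{flat}
\|\nabla'u_S\|_{L^2(A)}\le C\sqrt\eps.
\end{equation}

\emph{Step 2: removal of the small phases.} For $t\ge0$, let $F(t)$ be the least energy in $B_1$ with boundary values $(u_L,tu_s)$. These values move along geodesics, so $F$ is convex. Moreover $F(t)\le E(u_L)+t^2E(u_s)$, with equality at $t=1$. Hence $F'(1)=2E(u_s)$. If $v$ is the minimizer for $t=0$, then \eqref{size} gives
\begin{equation}\label{energy}
E(u_L)\le E(u)\le E(v)+2E(u_s)\le E(v)+C\kappa^2.
\end{equation}
By \eqref{subh} and the maximum principle, $d_X(u,v)\le C\kappa$. So $d_X(u_L,v)\le C\kappa$ as well.

The small phases of $v$ vanish. Different clusters do not compete, so $v$ is a product of harmonic maps $v_S$, one for each cluster. Also $0\le E(u_S)-E(v_S)\le C\kappa^2$. Apply Lemma \ref{l:mid} to $u_S$ and $v_S$, and use that $|Z_{v_S}|^2$ and $|\nabla'v_S|^2$ are subharmonic. This gives
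\[
\|Z_{v_S}\|_{L^2(B_1)}\le C\kappa,\qquad\|\nabla'v_S\|_{L^2(B_{1/2})}\le C\big(\kappa+\|\nabla'u_S\|_{L^2(A)}\big).
\]
No cluster consists of a single phase $P$. Otherwise $v_S$ would be a harmonic function and $\bar u_P=v_S(0)=|Z_{v_S}(0)|\le C\kappa$, which is false for small $\sigma$. So \eqref{flat} applies to every cluster.

\emph{Step 3: conclusion.} Use in turn \eqref{energy}, \eqref{mono}, \eqref{compare} and Lemma \ref{l:bilinear}:
\[
W_u(1)\le W_v(1)+C\kappa^2\le W_v(1/8)+C\kappa^2\le\sum_S\theta_{v_S}(1/8)+C\kappa^2\le C\kappa(\kappa+\sqrt\eps).
\]
The right side is $C(\sigma^{2-2\delta}+\sigma^{1+\delta})\le C\sigma^{1+\gamma}$, since $\gamma\le\delta\le1/16$.
\end{proof}

\begin{corollary}\label{c:decay}
If $v$ is harmonic in $B_1$ and $|\nabla v|\le1$, then for $r\le1/4$
\[
\theta(r)\le C|\log r|^{-1-2\gamma},\qquad\int_0^r\sqrt{\theta(2t)-\theta(t/2)}\,\frac{dt}t\le C|\log r|^{-\gamma}.
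\]
\end{corollary}

\begin{proof}
Since $\theta(1/2)\le C$, we may assume $r$ small. Let $\rho=r^{1/(2d+1)}$ and $r_P=\dist(0,\{v_P=0\})$. For some $R\in\{1,\rho,\dots,\rho^{2d}\}$, no $r_P$ lies in $(\rho R,R)$. The phases with $r_P\ge R$ are harmonic functions in $B_R$. They contribute at most $C(t/R)^2$ to $\theta(t)$ for $t\le R/2$. The other phases form a harmonic map $w$ in $B_R$, with $|w(0)|\le C\rho R$.

The numbers $y_k=W_w(2^{-k}R)$ are nonincreasing and $y_0\le|B_1|$. By Proposition \ref{p:loj}, $y_{k+1}\le C(y_k-y_{k+1})^{(1+\gamma)/2}$. This recursion gives
\[
y_k\le Ck^{-(1+\gamma)/(1-\gamma)}\le Ck^{-1-2\gamma}.
\]
Apply \eqref{compare} to $w$ at $t=\sqrt\rho R$. Since $t/2\ge r$, we obtain
\[
\theta(r)\le\theta(t/2)\le C|\log\rho|^{-1-2\gamma}+C\rho,
\]
which is the first estimate. By the Cauchy--Schwarz inequality, the part of the integral over $[s^2,s]$ is at most $C\sqrt{|\log s|\,\theta(2s)}\le C|\log s|^{-\gamma}$. Sum this over $s=r,r^2,r^4,\dots$
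\end{proof}

Set $\omega_0(r)=|\log r|^{-2\gamma/(N+2)}$.

\begin{lemma}\label{l:ray}
Let $v$ be as in Corollary \ref{c:decay}, let $|\xi|=1$ and $r\le1/4$, and put $g(t)=v_P(t\xi)$. There is $C_0$ such that, if $g(0)>0$ and $g'(0)\ge2C_0\omega_0(r)$, then $|g'-g'(0)|\le C_0\omega_0(r)$ on $[0,r]$.
\end{lemma}

\begin{proof}
Put $\eta=C_0\omega_0(r)$, so that $\eta\le1/2$. As long as $g'\ge\eta$ on $[0,t]$, we have $g(t)>\eta t$. So $v_P$ is positive and harmonic in $B_{\eta t}(t\xi)$. The vector field $\nabla^2v_P(x)\,x$ is harmonic there too. By the mean value property, \eqref{hess} and \eqref{mono},
\[
t^2|g''(t)|^2\le C\eta^{-N}\big(\theta(2t)-\theta(t/2)\big).
\]
Corollary \ref{c:decay} gives $\int|g''|\le C\eta^{-N/2}|\log r|^{-\gamma}$. This is less than $\eta$ if $C_0$ is large, so the condition $g'\ge\eta$ persists up to $t=r$.
\end{proof}

\subsection{Conclusion of the proof of the regularity results}
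Let $u\in\Lc_\Lambda(\Omega)$, and fix a compact set $K\subset\Omega$. Constants may now depend also on $\Lambda$, on $\dist(K,\pa\Omega)$ and on a bound for $|u|$ near $K$.

For $x\in K$, let $v^R$ be the harmonic replacement of $u$ in $B_R(x)$, and put $e_R^2=\fint_{B_{R/2}(x)}|\nabla v^R|^2$. Theorem \ref{t:limit} gives $d_X(v^R,v^{R/2})\le CR^2$. By Lemma \ref{l:cacc} and the subharmonicity of $|\nabla v^R|^2$, we get $e_{R/2}\le e_R+CR$. Hence, for all small $R$,
\begin{equation}\label{lip}
|\nabla v^R|\le C\quad\text{in }B_{R/4}(x).
\end{equation}
Taking $R=4|h|$ gives $|u(x+h)-u(x)|\le C|h|$. So $u$ is locally Lipschitz.

\begin{lemma}\label{l:cone}
There are $r_0>0$ and $\omega=C\omega_0$ such that, for $x\in K\cap\Omega_P$ and $|h|\le r_0$,
\begin{equation}\label{cone}
\nabla u_P(x)\cdot h\ge2\omega(|h|)|h|\quad\Longrightarrow\quad|u_P(x+h)-u_P(x)-\nabla u_P(x)\cdot h|\le\omega(|h|)|h|.
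\end{equation}
\end{lemma}

\begin{proof}
Let $\xi=h/|h|$ and $g(t)=u_P(x+t\xi)$. Define
\[
a(s)=\frac{g(s)-g(0)}s,\qquad q(s)=\frac{g(2s)-g(s)}s.
\]
We claim that, for small $s$,
\begin{equation}\label{step}
a(s)\ge C_1\omega_0(s)\quad\Longrightarrow\quad|a(s^{3/4})-q(s)|+|q(s^{3/4})-q(s)|\le C_2\omega_0(s).
\end{equation}
Put $R=s^{2/3}$ and $\tilde g(t)=v^R_P(x+t\xi)$, so that $|\tilde g-g|\le Cs^{4/3}$. The hypothesis provides $t_0\in(0,s)$ with $\tilde g(t_0)>0$ and $\tilde g'(t_0)\ge\frac12C_1\omega_0(s)$. By \eqref{lip} we can apply Lemma \ref{l:ray}, rescaled to $B_{R/8}(x+t_0\xi)$. Since $s^{3/4}/R=s^{1/12}$, for large $C_1$ it gives $|\tilde g'-\tilde g'(t_0)|\le C\omega_0(s)$ on $[s,2s^{3/4}]$. So $q(s)$, $q(s^{3/4})$ and $a(s^{3/4})$ all lie within $C\omega_0(s)$ of $\tilde g'(t_0)$. This proves \eqref{step}.

Now let $s_k=|h|^{(4/3)^k}$. Then $\sum_k\omega_0(s_k)\le C_3\omega_0(|h|)$, and both $a(s_k)$ and $q(s_k)$ tend to $g'(0)$. If $g'(0)>(C_1+C_2C_3)\omega_0(|h|)$, we can apply \eqref{step} successively, descending from an arbitrarily large $k$. We obtain $|a(|h|)-g'(0)|\le C_2C_3\omega_0(|h|)$.
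\end{proof}

\begin{proof}[Proof of Theorem \ref{t:reg}]
For $x\in\Gamma_P$, let $D_P(x)$ be the set of nonzero limits of $\nabla u_P(x_n)$ along sequences $x_n\to x$ in $\Omega_P$. By continuity, \eqref{cone} holds at $x$ with any $a\in D_P(x)$ in place of the gradient.

Discard the components which do not vanish at $x$. By Lemma \ref{l:split}, the maps $u(x+r\,\cdot)/r$ then converge, along a subsequence, to some $w\in\Lc_0(\R^N)$. For each $a\in D_P(x)$ we have $w_P(h)=a\cdot h$ on $\{a\cdot h>0\}$. Hence two distinct elements of $D_P(x)$ must point in opposite directions.

\emph{Step 1: if $a\in D_P(x)$, there are $Q\sim P$ and $t\ge(2d)^{-1/2}$ with $-ta\in D_Q(x)$.} Apply Lemma \ref{l:ham} to $w$, with $I=\{P\}$ and a ball tangent to $\{a\cdot h=0\}$. We may take for $c_Q$ the Lipschitz constant of $w_Q$. So some $c_Q$ is at least $(2d)^{-1/2}|a|$, and $D_Q(x)$ contains a vector of at least this length. Since $w_Pw_Q=0$, this vector is opposite to $a$.

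In particular $w_P=0$ on $\{a\cdot h<0\}$, and therefore $D_P(x)=\{a\}$.

\emph{Step 2: if $D_P(x)=\{a\}$, then $\nabla u_P\to a$ at $x$.} The only other possible limit is $0$. So in a small ball around $x$, the set $\Omega_P$ is the disjoint union of the open sets
\[
\Omega'=\{|\nabla u_P-a|<|a|/4\},\qquad\Omega''=\{|\nabla u_P|<|a|/4\}.
\]
Fix a small $t>0$. By \eqref{cone}, the segment $(x,x+ta]$ lies in $\Omega_P$, and $u_P$ has average slope close to $|a|$ on it. So the segment lies in $\Omega'$.

Suppose that $y\in\Omega''$ is so close to $x$ that $y+ta\in\Omega'$. Let $z$ be the first point of $\overline{\Omega'}$ on the segment from $y$ to $y+ta$. Then $z\ne y$, $z\in\Gamma_P$, and $D_P(z)$ contains a vector within $|a|/4$ of $a$. By Step 1 and \eqref{cone} at $z$, a competitor of $P$ is positive at $y$. This is impossible. So $\Omega''$ does not accumulate at $x$.

\emph{Step 3: items (1)--(3).} Step 2 gives the continuous extension of $\nabla u_P$. Let $x\in\Rc_P$. By \eqref{cone}, every nearby point of $\overline\Omega_P$ is the vertex of a fixed truncated open cone contained in $\Omega_P$, with axis $\nabla u_P(x)$. Its opening can be taken arbitrarily close to $\pi$ by shrinking the neighbourhood. So $\Omega_P$ is locally a Lipschitz epigraph, and its boundary has the continuous normal $\nabla u_P/|\nabla u_P|$. This proves (2) and the expansion in (1) on $\Rc_P$. At the other points of $\Gamma_P$ the expansion follows from $\nabla u_P\to0$. Item (3) is Lemma \ref{l:flat} applied to $w$.

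\emph{Step 4: item (4).} Let $\Lambda=0$. By \eqref{hess}, $\nabla^2u_P$ is square integrable on $\Omega_P\cap K$. Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. The support of $Y=\chi(|\nabla u_P|/\eps)\nabla u_P$ meets $\Gamma_P$ only in $\Rc_P$, so the divergence theorem applies to $Y$. In $\Omega_P$,
\[
|\dv Y|\le C|\nabla^2u_P|\,\mathbf 1_{\{\eps\le|\nabla u_P|\le2\eps\}},
\]
which tends to zero in $L^1(\Omega_P\cap K)$. Letting $\eps\to0$ gives the formula for $\Delta u_P$. The support of $\Delta u_P$ is all of $\Gamma_P$, by the strong maximum principle. Hence $\Rc_P$ is dense.

Finally, by Corollary \ref{c:decay}, the mean of $\pi$ over $B_r(x)$ differs from its limit as $r\to0$ by at most $C\int_0^r\theta(t)\,dt/t\le C|\log r|^{-2\gamma}$. These means are $C/r$-Lipschitz in $x$. Choosing $r=|x-y|^{1/2}$ gives the modulus, with $\tau=2\gamma$.
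\end{proof}

\section{A free boundary which is not $C^{1,\alpha}$}\label{s:ex}

We deform two crossing interfaces into two coinciding ones, and stop at a transition.

\begin{proof}[Proof of Theorem \ref{t:ex}]
Fix a small $\delta>0$. For $t\in[0,1]$, put $\ell_\pm=x_2\pm\delta(1-t)x_1$ and $b=(1+\delta^2t^2/2)^{1/2}$. Let $u^t$ be the minimizer in $B_1$ with the boundary values of
\begin{equation}\label{data}
\big(\ell_+^+,\ b\ell_+^-,\ \delta t\min(\ell_+,\ell_-)^+,\ b\ell_-^-,\ \ell_-^+\big).
\end{equation}
By uniqueness, $u^t$ is nonnegative and $u^t_{6-i}(x_1,x_2)=u^t_i(-x_1,x_2)$. For $t=0$ and $t=1$, the map \eqref{data} is itself harmonic. Indeed Lemma \ref{l:flat} applies, with $m_{12}=m_{45}=1$ and $m_{23}=m_{34}=\delta^2t^2/2$. By \eqref{subh}, $u^t$ depends continuously on $t$ in the uniform norm, and it lies within $C\delta$ of $(x_2^+,x_2^-,0,x_2^-,x_2^+)$. Lemmas \ref{l:ray} and \ref{l:cone} hold in $B_{1/2}$ with constants independent of $t$ and $\delta$.

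Let $g(y)=u^t_1(0,y)$. By Lemma \ref{l:ray} there is a small $r>0$ with this property: if $|y|\le r$, $g(y)>0$ and $g'(y)=1/2$, then $g'\le5/8$ on $[y,y+r]$. Put $y_0=r/4$. Take $\delta$ so small that $u^t_1,u^t_5>0$ on $\{x_2\ge y_0\}$, $g(y_0)<2y_0$ and $g'(y_0)>3/4$. Moving downwards from $y_0$, we then have $g'>1/2$ until $g$ vanishes. This happens within distance $r$, at a point $z_t$ of the axis. The lower bound on $g'$ shows that $z_t$ is continuous in $t$.

Let $\xi_i(t)=\nabla u_i^t(z_t)$, with $\xi_i(t)=0$ if $z_t$ is not on the $i$-th free boundary. We have $|\xi_1|=|\xi_5|\ge1/2$. By the reflection law, $\xi_2$ is opposite to $\xi_1$ and at least as long. The same holds for $\xi_4$ and $\xi_5$. Moreover
\[
|\xi_3|^2=|\xi_2|^2+|\xi_4|^2-|\xi_1|^2-|\xi_5|^2.
\]
Property \eqref{cone} passes to uniform limits and determines any nonzero gradient. Hence $\xi_1,\xi_2,\xi_4,\xi_5$ are continuous in $t$, and so is $|\xi_3|$. The sets
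\[
T_0=\{t:\xi_1(t)\text{ is not vertical}\},\qquad T_1=\{t:\xi_3(t)\ne0\}
\]
are therefore open in $[0,1]$, with $0\in T_0$ and $1\in T_1$. They are disjoint. Indeed, a nonzero $\xi_3$ is opposite both to $\xi_2$ and to its mirror image $\xi_4$, which forces these vectors to be vertical. So some $t\in(0,1)$ belongs to neither set. Let $u=u^t$ and $z=z_t$.

Near $z$, the sets $\{u_1>0\}$ and $\{u_5>0\}$ are $C^1$ domains with horizontal tangent at $z$. Let $D$ be the component of their intersection containing $B_1\cap\{x_2\ge y_0\}$. It contains truncated sectors with vertex $z$ and any opening less than $\pi$. In $D$ we have $u_2=u_4=0$, so $u_3$ is harmonic by Corollary \ref{c:self}. It is positive there because of its boundary values. Comparison with the homogeneous harmonic functions of the sectors gives, for every $\alpha>0$ and small $h>0$,
\begin{equation}\label{slow}
u_3(z+he_2)\ge c_\alpha h^{1+\alpha},\qquad\text{although}\quad\nabla u_3(z)=0.
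\end{equation}

Suppose that $\pa\{u_1>0\}$ were $C^{1,\alpha}$ near $z$. By symmetry, $D$ would contain a $C^{1,\alpha}$ domain with $z$ on its boundary. Hopf's lemma, which holds in such domains, would give $\nabla u_3(z)\ne0$.

Suppose that $|\nabla u|^2$ were $C^{0,2\alpha}$ at $z$. Green's formula would give $\theta(r)\le Cr^{2\alpha}$ at $z$. By \eqref{hess} and interior estimates, $|\nabla^2u_3(z+he_2)|\le Ch^{\alpha-1}$. Then $u_3(z+he_2)\le Ch^{1+\alpha}$, which contradicts \eqref{slow} with $\alpha/2$ in place of $\alpha$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:cube}]
Harmonic maps are continuous \cite{GS}, so we may work in the open star of a vertex. Its link is a flag complex. Hence the star is locally isometric to $X\cap[0,1)^d$, where the indices are the edges at the vertex and $i\sim j$ if the two edges span no square. Taking absolute values shows that a harmonic map into $X\cap[0,\infty)^d$ is harmonic into $X$. Now apply Theorems \ref{t:reg} and \ref{t:ex}.
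\end{proof}

\appendix
\section{Convexity inequalities}

The space $X$ is the Euclidean cone over the all-right spherical complex whose simplices are the sets of pairwise noncompeting phases. This complex is flag. So $X$ is CAT(0), by the theorems of Gromov and Berestovskii \cite[II.5.18, II.3.14]{BH}. In particular $d_X$ is convex on $X\times X$, and energy minimizers with given trace exist and are unique \cite{GS,KS}.

We have $|s-t|\le d_X(s,t)\le|s-t|_1$, and the speed of a curve for $d_X$ equals its Euclidean speed almost everywhere. Setting some phases equal to zero is a $1$-Lipschitz retraction. Geodesic interpolation is locally Lipschitz and commutes with dilations. Since $X$ is a cone, the midpoint $\bar s$ of $s$ and $t$ satisfies
\begin{equation}\label{midpoint}
|\bar s|^2=\tfrac12|s|^2+\tfrac12|t|^2-\tfrac14d_X(s,t)^2.
\end{equation}
The next two lemmas are variants of the convexity arguments in \cite[Section 2]{KS}.

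\begin{lemma}\label{l:mid}
Let $w\in H^1(B_1;X)$ be bounded, and let $v$ be its harmonic replacement. Then
\begin{align*}
\sum_k\int_{B_1}\big(|\pa_kw|-|\pa_kv|\big)^2&\le2\big(E(w)-E(v)\big),\\
\int_{B_1\setminus B_{1/2}}\big(|Z_w|-|Z_v|\big)^2&\le2\big(E(w)-E(v)\big)+C\int_{B_1}d_X(w,v)^2.
\end{align*}
\end{lemma}

\begin{proof}
Let $\bar w$ be the pointwise midpoint of $w$ and $v$. For $\xi\in\R^N$ and $c\in\R$, the midpoint of the curves $e^{-ct}w(x+t\xi)$ and $e^{-ct}v(x+t\xi)$ has at most their average speed. So almost everywhere, for all $\xi$ and $c$, the operator $D=\pa_\xi-c$ satisfies $|D\bar w|\le\frac12(|Dw|+|Dv|)$. Equivalently,
\[
\tfrac12|Dw|^2+\tfrac12|Dv|^2-|D\bar w|^2\ge\tfrac14\big(|Dw|-|Dv|\big)^2.
\]
Since $E(\bar w)\ge E(v)$, the choice $c=0$ gives the first estimate.

For the second, take $c=0$ in the spherical directions. In the radial direction take a smooth $c(r)$ which vanishes near $0$ and equals $1/r$ for $r\ge1/2$. Use $|\pa_rw|^2=|Dw|^2+c\,\pa_r|w|^2-c^2|w|^2$ and \eqref{midpoint}. With $\psi=d_X(w,v)^2$, we obtain
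\[
\int_{B_1}\big(|Dw|-|Dv|\big)^2+\int_{B_1}\big(c\,\pa_r\psi-c^2\psi\big)\le2\big(E(w)-E(v)\big).
\]
Since $\psi$ vanishes on $\pa B_1$, an integration by parts completes the proof.
\end{proof}

\begin{lemma}\label{l:cacc}
If $v,w$ are harmonic in $\Omega$ and $\zeta\in C_c^\infty(\Omega;[0,1])$, then
\[
\sum_k\int\zeta^2\big(|\pa_kv|-|\pa_kw|\big)^2\le C\int|\nabla\zeta|^2d_X(v,w)^2.
\]
\end{lemma}

\begin{proof}
Let $\eta=\zeta^2/4$. Move $v$ towards $w$, and $w$ towards $v$, by the fraction $\eta$ of the geodesic joining them. Call the resulting maps $v_\eta$ and $w_\eta$.

Let $y=x+he_k$. By Reshetnyak's majorization theorem \cite{Re}, the geodesic quadrilateral with vertices $v(x),v(y),w(y),w(x)$ is the image of the boundary of a convex plane quadrilateral with the same side lengths, under a $1$-Lipschitz map of that quadrilateral. Write the plane vertices as $0$, $ha$, $D+hb$, $D$. Put $\Xi=\eta(b-a)+\pa_k\eta\,D$. Up to $o(1)$, the squared difference quotients of $v_\eta$ and $w_\eta$ have sum at most
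\[
|a+\Xi|^2+|b-\Xi|^2\le|a|^2+|b|^2-\tfrac18\zeta^2|b-a|^2+C|\nabla\zeta|^2|D|^2.
\]
Here $|D|=d_X(v,w)$, while $|a|\to|\pa_kv|$ and $|b|\to|\pa_kw|$ almost everywhere as $h\to0$. Use $|b-a|\ge\big||b|-|a|\big|$, sum over $k$ and integrate. The minimality of $v$ and $w$ gives the result.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BH} M. R. Bridson and A. Haefliger, \emph{Metric Spaces of Non-Positive Curvature}, Springer, 1999.
\bibitem{CL} L. A. Caffarelli and F.-H. Lin, Singularly perturbed elliptic systems and multi-valued harmonic functions with free boundaries, \emph{J. Amer. Math. Soc.} 21 (2008).
\bibitem{CSV} M. Colombo, L. Spolaor and B. Velichkov, A logarithmic epiperimetric inequality for the obstacle problem, \emph{Geom. Funct. Anal.} 28 (2018).
\bibitem{CTV} M. Conti, S. Terracini and G. Verzini, An optimal partition problem related to nonlinear eigenvalues, \emph{J. Funct. Anal.} 198 (2003).
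\bibitem{DWZ} E. N. Dancer, K. Wang and Z. Zhang, The limit equation for the Gross--Pitaevskii equations and S. Terracini's conjecture, \emph{J. Funct. Anal.} 262 (2012).
\bibitem{DM} G. Daskalopoulos and C. Mese, On the singular set of harmonic maps into DM-complexes, \emph{Mem. Amer. Math. Soc.} 239 (2016).
\bibitem{GiS} L. Giaretto and N. Soave, Partial segregation of arbitrary order: regularity and free boundaries, arXiv:2612.01239.
\bibitem{GS} M. Gromov and R. Schoen, Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one, \emph{Publ. Math. IH\'ES} 76 (1992).
\bibitem{JLM} P. Juutinen, P. Lindqvist and J. J. Manfredi, On the equivalence of viscosity solutions and weak solutions for a quasi-linear equation, \emph{SIAM J. Math. Anal.} 33 (2001).
\bibitem{KPT} C. Kenig, D. Preiss and T. Toro, Boundary structure and size in terms of interior and exterior harmonic measures in higher dimensions, \emph{J. Amer. Math. Soc.} 22 (2009).
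\bibitem{KS} N. J. Korevaar and R. Schoen, Sobolev spaces and harmonic maps for metric space targets, \emph{Comm. Anal. Geom.} 1 (1993).
\bibitem{NTTV} B. Noris, H. Tavares, S. Terracini and G. Verzini, Uniform H\"older bounds for nonlinear Schr\"odinger systems with strong competition, \emph{Comm. Pure Appl. Math.} 63 (2010).
\bibitem{OP} M. Owen and J. S. Provan, A fast algorithm for computing geodesic distances in tree space, \emph{IEEE/ACM Trans. Comput. Biol. Bioinform.} 8 (2011).
\bibitem{RTT} M. Ramos, H. Tavares and S. Terracini, Extremality conditions and regularity of solutions to optimal partition problems involving Laplacian eigenvalues, \emph{Arch. Ration. Mech. Anal.} 220 (2016).
\bibitem{Re} Yu. G. Reshetnyak, Inextensible mappings in a space of curvature no greater than $K$, \emph{Siberian Math. J.} 9 (1968).
\bibitem{Si} L. Simon, Asymptotics for a class of non-linear evolution equations, with applications to geometric problems, \emph{Ann. of Math.} 118 (1983).
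\bibitem{STTZ} N. Soave, H. Tavares, S. Terracini and A. Zilio, H\"older bounds and regularity of emerging free boundaries for strongly competing Schr\"odinger equations with nontrivial grouping, \emph{Nonlinear Anal.} 138 (2016); arXiv:1506.00800.
\bibitem{ST} N. Soave and S. Terracini, On some singularly perturbed elliptic systems modeling partial segregation: uniform H\"older estimates and basic properties of the limits, arXiv:2409.11976.
\bibitem{SZ} N. Soave and A. Zilio, Uniform bounds for strongly competing systems: the optimal Lipschitz case, \emph{Arch. Ration. Mech. Anal.} 218 (2015).
\bibitem{TT} H. Tavares and S. Terracini, Regularity of the nodal set of segregated critical configurations under a weak reflection law, \emph{Calc. Var. Partial Differential Equations} 45 (2012).
\bibitem{WZ} K. Wang and Z. Zhang, Some new results in competing systems with many species, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 27 (2010).
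\bibitem{We} G. S. Weiss, A homogeneity improvement approach to the obstacle problem, \emph{Invent. Math.} 138 (1999).
\end{thebibliography}

\end{document}
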